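# Quantum samples under label mismatch, and the price of tolerance

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum sample from a distribution $p$ on $[n]$ is the state $\sum_i\sqrt{p(i)}\,|i\rangle$. We determine what such samples are worth when the labels of the domain carry no information. Every label-invariant problem solvable with $m$ quantum samples is solvable with $\tilde O(m^2)$ classical samples and one additional number, the Hellinger affinity of $p$ to the uniform distribution. The exponent $2$ is optimal. We then show that estimating the entropy, the sorted distribution, or the distance to uniformity takes $\Theta(n/\log^3 n)$ quantum samples, and we determine how the cost of uniformity testing depends on the tolerance. Non-tolerant uniformity testing takes $O(1)$ quantum samples. The gap between testing and tolerant testing is therefore nearly the largest possible, with no promise on the input.

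## 1 Introduction

Suppose that a device delivers your data in superposition, but its outputs were relabeled before it reached you. Measuring a copy gives an ordinary sample. Projecting a copy onto the uniform superposition gives something new: a few copies tell you whether the data is uniform, however large the domain. Could a cleverer experiment, acting on many copies at once, reveal much more?

Formally, an algorithm receives copies of $\psi_p=\sum_{i=1}^n\sqrt{p(i)}\,|i\rangle$, called *quantum samples*. It may apply any joint measurement and must succeed with probability at least $2/3$. A decision problem is *label-invariant* if its yes-instances and no-instances are each closed under permutations of $[n]$. The basic example is *tolerant uniformity testing*, in which $u$ is the uniform distribution and $0\le\varepsilon'<\varepsilon$:

- if $d_{\rm TV}(p,u)\le\varepsilon'$, the algorithm must accept;
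- if $d_{\rm TV}(p,u)>\varepsilon$, the algorithm must reject.

Canonne and Wimmer [CW21] found an exponential gap between tolerant and non-tolerant identity testing, under the promise that the input is a relabeling of the reference distribution. Without a promise, the gap for label-invariant properties and classical samples is at most quadratic, up to logarithmic factors [CFGMS22]. We show that with quantum samples a much larger gap occurs for uniformity itself. We also identify the only source of large quantum advantages for label-invariant problems.

### 1.1 Our results

Call the two measurements above *basic*. The first is in the computational basis. The second is the projection onto $\psi_u$, which accepts with probability $a(p)^2$, where $a(p)=\sum_i\sqrt{p(i)/n}$ is the *affinity* of $p$ to uniform. Our main result is that these two measurements suffice, at a quadratic cost.

**Theorem 1.1** (Corollary 3.2 and Theorem 3.6, informal). *Every label-invariant problem solvable with $m$ quantum samples is solvable with $O(m^2\log^9 m)$ basic measurements, regardless of the domain size. The exponent $2$ cannot be improved.*

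Every superquadratic advantage for such problems thus comes from the single number $a(p)$. Our next result gives the exact cost of the standard estimation problems, for which $\Theta(n/\log n)$ classical samples are necessary and sufficient at constant accuracy.

**Theorem 1.2** (Theorems 4.2 and 4.6, informal). *For small $\varepsilon\ge(\log n)^{-1/3}$, learning $p$ up to relabeling to distance $\varepsilon$ takes $\Theta\big(n/(\varepsilon^4\log^3 n)\big)$ quantum samples. Estimating the entropy to a small constant error takes $\Theta(n/\log^3n)$.*

Finally, the cost of tolerance jumps abruptly when $\varepsilon'$ reaches the order of $\varepsilon^2$.

**Theorem 1.3** (Proposition 4.1 and Theorems 4.2 and 4.6, informal). *Tolerant uniformity testing takes $O(1/\varepsilon^2)$ quantum samples if $\varepsilon'\le\varepsilon^2/4$. For a constant $C$, if $C\varepsilon^2\le\varepsilon'\le\varepsilon/C$ and $\varepsilon\ge(\log n)^{-1/3}$, it takes*
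$$\Theta\Big(\frac{n}{\log^3 n}\Big(\frac{\varepsilon'}{\varepsilon^2}\Big)^4\Big).$$

All bounds concern the number of copies; we make no claim about running time. We do not determine the logarithmic factor in Theorem 1.1, or the behavior in the window $\varepsilon^2/4<\varepsilon'<C\varepsilon^2$.

### 1.2 Previous work

With classical samples, uniformity testing takes $\Theta(\sqrt n/\varepsilon^2)$ samples [Pan08]. The $n/\log n$ rate for estimation is due to Valiant and Valiant [VV11]; see also [JVHW15, WY16, HJW18]. The classical tradeoff between $\varepsilon'$ and $\varepsilon$ was determined in [CJKL22]. Section 4 uses the method of these papers, polynomial approximation and moment matching, together with its Gaussian version [CL11]. The exponents change because the polynomials are now in $\sqrt{p(i)}$.

Quantum samples appear in [AT03], and their use in PAC learning is settled in [AW18]. Belovs [Bel19] compares the access models and notes that the overlap with $\psi_u$ solves the collision problem. Most work on quantum distribution testing, such as [BHH11, GL20], instead counts queries to an oracle.

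The closest results to ours concern flat distributions. They give lower bounds for estimating the size of a set from its uniform superposition [AKKT20], and show that random subset states are indistinguishable from Haar-random states [GB23, JMSW24]. Theorem 3.1 applies to every distribution. It is a sampling counterpart of the theorems that limit quantum query speedups for symmetric functions [AA14, Cha19].

We borrow three further tools. Naik [Nai26] uses a coherent superposition of copy numbers to make lower bounds factorize, as we do. The measurement in Section 4.1 is Hayashi's [Hay98], written in Gaussian form. Lemma 3.3 compares a randomly permuted product with an i.i.d. product, a question studied classically by Han and Niles-Weed [HN24].

**Organization.** Section 2 collects the background. Section 3 proves Theorem 1.1, and Section 4 proves Theorems 1.2 and 1.3. Each of these two sections gives the upper bound first.

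## 2 Preliminaries

Logarithms are natural, and $\lesssim$, $\asymp$ hide absolute constants. A *batch* consists of $\mathrm{Poi}(M)$ classical samples, so its counts $N_i\sim\mathrm{Poi}(Mp(i))$ are independent. Aborting when a Poisson number of samples exceeds twice its mean changes our success probabilities by $o(1)$.

The state of $m$ quantum samples after a uniformly random relabeling $\pi$ is
$$\rho_m(p)=\mathbb E_\pi\,\big(\psi_{p\circ\pi}\psi_{p\circ\pi}^\dagger\big)^{\otimes m}.$$

The *Bures distance* $\beta(\rho,\sigma)$ is the least Euclidean distance between purifications of $\rho$ and $\sigma$. It is a metric that contracts under channels, and $\beta^2$ is subadditive over tensor products [Wat18]. If $D$ is the quantum relative entropy and the support of $\rho$ lies in that of $\sigma$, then
$$\tfrac14\|\rho-\sigma\|_1^2\le\beta(\rho,\sigma)^2\le D(\rho\|\sigma)\le\log\operatorname{Tr}\big(\sigma^{-1/2}\rho\,\sigma^{-1/2}\rho\big).\tag{1}$$
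The last two inequalities follow from monotonicity of the sandwiched Rényi divergence in its order [MDSFT13].

We use *coherent states* as the quantum form of Poissonization. A *mode* is a copy of $\ell^2(\mathbb N)$ with basis $e_0,e_1,\dots$. For $x\in\mathbb R$ and $v\in\mathbb R^n$, put
$$\phi_x=e^{-x^2/2}\sum_{j\ge0}\frac{x^j}{\sqrt{j!}}\,e_j,\qquad \Gamma(x)=\phi_x\phi_x^\dagger,$$
$$\Gamma(v)=\bigotimes_i\Gamma(v_i),\qquad\Omega(v)=\mathbb E_\pi\,\Gamma(v\circ\pi).$$
For nonzero $v\ge0$, let $p_v(i)=v_i^2/\|v\|^2$. The space of $n$ modes is $\bigoplus_k\mathrm{Sym}^k(\mathbb C^n)$, and
$$\bigotimes_i\phi_{v_i}=e^{-\|v\|^2/2}\bigoplus_k \frac{v^{\otimes k}}{\sqrt{k!}}.$$
Measuring $k$ therefore turns $\Gamma(v)$ into $\mathrm{Poi}(\|v\|^2)$ quantum samples from $p_v$.

For real $b$, the displacement unitary $U_b$ maps $\phi_x$ to $\phi_{x+b}$. It moves each of $e_0,e_1$ by at most $\sqrt3\,|b|$.

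## 3 Testing

### 3.1 Upper bound

We prove that basic measurements suffice to reconstruct the relabeled state itself.

**Theorem 3.1.** *For all $n$ and $m\ge2$, there is an algorithm that applies basic measurements to $O(m^2\log^9m)$ quantum samples from $p$ and, with probability at least $9/10$, outputs a distribution $q$ with $\|\rho_m(p)-\rho_m(q)\|_1\le1/10$.*

**Corollary 3.2.** *A label-invariant problem solvable with $m\ge 2$ quantum samples is solvable with $O(m^2\log^9m)$ basic measurements. If all its instances have support size at most $n/(Cm^3)$, for a large constant $C$, then that many classical samples suffice.*

*Proof.* By invariance, the quantum algorithm accepts $\rho_m(p)$ with probability at least $2/3$ on yes-instances and at most $1/3$ on no-instances. Compute its acceptance probability on $\rho_m(q)$ and compare it with $1/2$.

Under the support condition, $a(p)^2\le1/(Cm^3)$. With probability $0.99$ all the projections then reject, so they need not be performed. ∎

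The key fact is that small centered amplitudes, once permuted, reveal only their norm. Let $\tau_s=(1-s)e_0e_0^\dagger+s\,e_1e_1^\dagger$.

**Lemma 3.3.** *Let $g\in\mathbb R^N$ satisfy $\sum_ig_i=0$ and $\|g\|_\infty\le w\le1/2$, and put $V=\|g\|^2$. For every $T\ge2$,*
$$\beta\big(\Omega(g),\tau_{V/N}^{\otimes N}\big)^2\lesssim w\log T+Vw^2+V/T.$$

*Proof.* Let $X$ be a uniformly random entry of $g$. Put $s=\mathbb EX^2=V/N$ and $\rho=\mathbb E\,\Gamma(X)$.

We first compare $\rho$ with $\tau_s$. Regard $\phi_X$ and $\sqrt{1-s}\,e_0+Xe_1$ as vectors in $L^2\otimes\ell^2$. The first purifies $\rho$. The second purifies $\tau_s$, because $\mathbb EX=0$. Their squared distance is
$$\mathbb E\big(e^{-X^2/2}-\sqrt{1-s}\big)^2+\mathbb E\,X^2\big(1-e^{-X^2/2}\big)^2+\mathbb E\big(1-e^{-X^2}(1+X^2)\big)\lesssim\mathbb EX^4\le sw^2.$$
Hence $\beta(\rho^{\otimes N},\tau_s^{\otimes N})^2\lesssim Vw^2$. It remains to compare $\Omega(g)$ with $\rho^{\otimes N}$.

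Equip Hermitian operators on the support of $\rho$ with the Hilbert norm $\|Y\|_\rho^2=\operatorname{Tr}(\rho^{-1/2}Y\rho^{-1/2}Y)$. Let $c_j=w^j/\sqrt{j!}$. By Cauchy–Schwarz,
$$\Gamma(g_i)\preceq A:=\Big(\sum_jc_j\Big)\operatorname{diag}(c_j)\qquad\text{for every }i.$$
The positive operators $N^{-1}\rho^{-1/2}\Gamma(g_i)\rho^{-1/2}$ sum to a projector, so
$$\chi^2:=\mathbb E\|\Gamma(X)-\rho\|_\rho^2=\mathbb E\|\Gamma(X)\|_\rho^2-1\le\operatorname{Tr}A-1\le(1-w)^{-2}-1\lesssim w.$$

Let $\Omega'$ be the marginal of $\Omega(g)$ on the first $N'=N-\lfloor N/T\rfloor$ modes. Given $\pi(1),\dots,\pi(k-1)$, mode $k$ is in the state $\rho_k$ that averages $\Gamma(g_i)$ over the $N-k+1$ unused indices. These indices form a uniformly random subset, so
$$\mathbb E\|\rho_k-\rho\|_\rho^2\le\frac{\chi^2}{N-k+1}.$$

The earlier modes can be prepared from $\pi(1),\dots,\pi(k-1)$. By data processing, the entropy of mode $k$ conditional on those modes is at least $\mathbb E\,S(\rho_k)$, where $S$ is the von Neumann entropy. The chain rule and (1) give
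$$D(\Omega'\|\rho^{\otimes N'})\le\sum_{k\le N'}\mathbb E\,D(\rho_k\|\rho)\le\sum_{k\le N'}\frac{\chi^2}{N-k+1}\lesssim w\log T.$$

Finally, under either $\Omega(g)$ or $\rho^{\otimes N}$, the last $\lfloor N/T\rfloor$ modes are all in state $e_0$ except with probability at most $V/T$. Projecting a purification onto this event shows that resetting those modes to $e_0$ moves either state by $O(\sqrt{V/T})$ in Bures distance. The triangle inequality and (1) finish the proof. ∎

*Proof of Theorem 3.1.* We may assume that $m$ is large and prove the bound for $\rho_{\lfloor m/2\rfloor}$. The notation $o(1)$ refers to $m\to\infty$, uniformly in $n$. Set
$$\alpha_i=\sqrt{m\,p(i)},\qquad\ell=\log m,\qquad\Delta=m^{-1/2}\ell^{-3},\qquad M=m\ell^2/\Delta^2=m^2\ell^8.$$
For a set $B\subseteq[n]$ and a vector $v$, write
$$s_B(v)=\sum_{i\in B}v_i,\qquad V_B(v)=\sum_{i\in B}\big(v_i-s_B(v)/|B|\big)^2.$$

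> **Algorithm 1.**
> 1. Draw a batch and put $b_i=\sqrt{mN_i/M}$.
> 2. Form the buckets $B_0=\{i:b_i<20\Delta\}$ and $B_j=\{i:j\Delta\le b_i<(j+1)\Delta\}$ for $20\le j<\lfloor 1/(\Delta\ell^2)\rfloor$. Every remaining index forms its own bucket. Discard empty buckets.
> 3. For each bucket $B$, compute estimates $\hat s_B,\hat V_B$ as in Claim 3.4.
> 4. Output $p_v$ for any *admissible* $v$, meaning $v\ge0$, $\|v\|^2=m$, $\|v-b\|_\infty\le\Delta$, and
> $$\mathrm{Disc}(v):=\sum_B\Big(\frac{(s_B(v)-\hat s_B)^2}{|B|}+|V_B(v)-\hat V_B|\Big)\le\frac1\ell.$$

For $Z\sim\mathrm{Poi}(\Lambda)$, we have $\Pr[|\sqrt Z-\sqrt\Lambda|>\ell]\lesssim\Lambda e^{-\Omega(\ell^2)}$. For $\Lambda\ge1$ this is the Chernoff bound. For $\Lambda<1$ it follows from $\Pr[Z\ge k]\le\Lambda/k!$. The means of the counts sum to $M$, so $\|\alpha-b\|_\infty\le\Delta$ with probability $1-o(1)$. Fix a first batch for which this holds.

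Outside $B_0$ we have $\alpha_i/b_i\in[0.95,1.05]$, so $\sum_{i\notin B_0}b_i^2\lesssim m$. It follows that $O(m/\Delta^2)$ indices lie outside $B_0$, and that there are $O(m\ell^4)$ buckets in total. By Cauchy–Schwarz,
$$\sum_{j\ge20}\sqrt{|B_j|}\lesssim\Big(\sum_jj^2|B_j|\Big)^{1/2}\lesssim\frac{\sqrt m}\Delta.\tag{2}$$

**Claim 3.4.** *Using $O(\ell)$ further batches and $\lceil M\rceil$ projections, one can compute estimates with $\mathbb E\,\mathrm{Disc}(\alpha)\lesssim\ell^{-2}$.*

*Proof.* We first build nearly unbiased estimates of the amplitudes outside $B_0$. Draw $K=\lceil10\log_2m\rceil$ batches, with counts $N_i^{(r)}$. For $i\notin B_0$, put
$$X_r=\frac{mN_i^{(r)}}{Mb_i^2}-1,\qquad Y_i=b_i\sum_{k=0}^K\binom{1/2}{k}X_1\cdots X_k.$$
The $X_r$ are independent, with mean $\alpha_i^2/b_i^2-1\in[-0.11,0.11]$ and variance $O(\Delta^2/(\ell^2b_i^2))$. In particular $\mathbb EX_r^2\le1/4$, and so
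$$\operatorname{Var}(X_1\cdots X_k)\le k\,4^{1-k}\operatorname{Var}X_1.$$
The binomial series for the square root now gives
$$|\mathbb EY_i-\alpha_i|\le m^{-9},\qquad\operatorname{Var}Y_i\lesssim\Delta^2.$$
The $Y_i$ are independent. There are $O(m/\Delta^2)$ of them, so their bias is negligible in every bound below. Let $(Y_i')$ be an independent repetition.

*Buckets other than $B_0$.* Put $\hat s_B=\sum_{i\in B}Y_i$. Then $\mathbb E(\hat s_B-s_B(\alpha))^2\lesssim|B|\Delta^2$. These terms contribute $O(m\ell^4\Delta^2)=O(\ell^{-2})$ to $\mathbb E\,\mathrm{Disc}(\alpha)$. For singletons, put $\hat V_B=0$.

For $B=B_j$, let $c=j\Delta$, so that $|\alpha_i-c|\le2\Delta$ on $B$. Clip $\hat s_B$ to the interval $|B|(c\pm2\Delta)$, which can only reduce its error. Put
$$\hat V_B=\sum_{i\in B}(Y_i-c)(Y_i'-c)-\frac{(\hat s_B-|B|c)^2}{|B|}.$$
Each summand estimates $(\alpha_i-c)^2$ with variance $O(\Delta^4)$. The last term has error at most $4\Delta|\hat s_B-s_B(\alpha)|$. Thus $\mathbb E|\hat V_B-V_B(\alpha)|\lesssim\sqrt{|B|}\,\Delta^2$. By (2), the total contribution is $O(\Delta\sqrt m)=O(\ell^{-3})$.

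*The bucket $B_0$.* This is the only place where the affinity is used. Write $N=|B_0|$ and
$$s=s_{B_0}(\alpha)=\sqrt{mn}\,a(p)-\sum_{i\notin B_0}\alpha_i.$$
Let $\hat a$ be the square root of the fraction of projections that accept. Then $\mathbb E(\hat a-a(p))^2\le1/M$. Substitute $\hat a$ and the $Y_i$ into the formula for $s$. Clip the result to $[0,Nr]$, where $r=\min(21\Delta,\sqrt{m/N})$; this interval contains $s$. Since $n\lesssim N+m/\Delta^2$, the resulting estimate $\hat s$ satisfies
$$\mathbb E(\hat s-s)^2\lesssim mn/M+m\lesssim N\Delta^2+m.$$
Together with the clipping, this gives
$$\frac{\mathbb E(\hat s-s)^2}N\lesssim\min\Big(\Delta^2+\frac mN,\;N\Delta^2\Big)\lesssim\Delta\sqrt m.$$

Next, $V_{B_0}(\alpha)=m\,p(B_0)-s^2/N$. One more batch estimates the first term with expected error at most $m/\sqrt M\le\Delta\sqrt m$. Substituting $\hat s$ into the second term gives expected error at most
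$$2r\,\mathbb E|\hat s-s|\lesssim r(\sqrt N\Delta+\sqrt m)\lesssim\Delta\sqrt m.$$
So $B_0$ contributes $O(\ell^{-3})$. ∎

By Markov's inequality, $\alpha$ is admissible with probability $1-o(1)$.

**Claim 3.5.** *If $v$ and $v'$ are admissible, then $\beta(\Omega(v),\Omega(v'))^2\lesssim1/\ell$.*

*Proof.* Let $\tilde\Omega(v)$ be the average of $\Gamma(v\circ\pi)$ over the permutations that preserve every bucket. It is a tensor product over the buckets. On a bucket $B$, write $v=\mu_B\mathbf 1+g$ with $\mu_B=s_B(v)/|B|$. The corresponding factor is $\Omega(g)$ displaced by $\mu_B$ in every mode, and $\|g\|_\infty\le21\Delta$. Define
$$\sigma(v)=\bigotimes_B\Big(U_{\mu_B}\,\tau_{V_B(v)/|B|}\,U_{\mu_B}^\dagger\Big)^{\otimes|B|}.$$

The factors of $\tilde\Omega(v)$ and $\sigma(v)$ agree on singletons. On the other buckets, of which there are $O(1/(\Delta\ell^2))$, apply Lemma 3.3 with $T=m^2$. Since $\sum_BV_B(v)\le m$,
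$$\beta(\tilde\Omega(v),\sigma(v))^2\lesssim\frac{\Delta\ell}{\Delta\ell^2}+m\Delta^2+\frac1m\lesssim\frac1\ell.$$
The same bound holds for $v'$.

We have $\beta(\tau_s,\tau_{s'})^2\le2|s-s'|$ and $\beta(\tau_s,U_b\tau_sU_b^\dagger)\lesssim|b|$. Therefore
$$\beta(\sigma(v),\sigma(v'))^2\lesssim\mathrm{Disc}(v)+\mathrm{Disc}(v')\le2/\ell.$$
A uniformly random permutation of all the modes maps $\tilde\Omega(v)$ to $\Omega(v)$ and cannot increase the distance. ∎

To conclude, measure the number $k$ of copies in $\Omega(v)$. Keep $\lfloor m/2\rfloor$ of them if $k\ge m/2$, and report failure otherwise. This channel outputs $\rho_{\lfloor m/2\rfloor}(p_v)$ with a probability that is at least $1/2$ and is the same for all admissible $v$. Claim 3.5 and (1) give
$$\|\rho_{\lfloor m/2\rfloor}(p)-\rho_{\lfloor m/2\rfloor}(p_v)\|_1=o(1).$$
The algorithm uses $O(\ell M)=O(m^2\ell^9)$ copies. ∎

### 3.2 Lower bound

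The quadratic loss is necessary, because a coherent measurement of a single collision reveals a fractional moment of $p$.

**Theorem 3.6.** *For every fixed $\eta\in(0,1)$ and all large $k$, some label-invariant problem on $[k^3]$ is solvable with $O_\eta(\sqrt k)$ quantum samples but requires $\Omega(k^{1-\eta})$ basic measurements.*

*Proof.* Fix an integer $d>1/\eta$. The function $w^{3/2}$ is not a polynomial on $[1,2]$. By duality, there are probability measures $\mu,\nu$ on $[1,2]$ with equal moments up to degree $d$ and different $3/2$-moments.

Draw $w_1,\dots,w_k$ independently from one of these measures, and let $p(i)=w_i/\sum_jw_j$ for $i\le k$. All nonzero masses lie in $[1/(2k),2/k]$. The quantity
$$\Phi(p)=\sqrt k\sum_ip(i)^{3/2}$$
concentrates around two different constants. Choose $\Phi_0<\Phi_1$ strictly between them. The problem is to distinguish $\Phi\le\Phi_0$ from $\Phi\ge\Phi_1$, among distributions with $k$ nonzero masses in this range.

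*Basic measurements.* Since $a(p)^2\le k^{-2}$, any $k$ projections all reject with probability $1-o(1)$. It therefore suffices to consider classical samples.

Let $\lambda=k^{-\eta}$. With high probability, independent counts $\mathrm{Poi}(\lambda w_i)$ supply at least $k^{1-\eta}/2$ samples from $p$. Expand the mass function of $\mathrm{Poi}(\lambda w)$ in powers of $\lambda w$. Its $r$-th coefficient has $\ell_1$ norm $2^r/r!$. The two mixtures are thus at distance $O(\lambda^{d+1})$ in each coordinate, and at total distance $O(k\lambda^{d+1})=o(1)$.

*Joint measurements.* Take $s+1$ copies, where $s=\lfloor c\sqrt k\rfloor$ and $c$ is a small constant. For a set $S$ of size $s$ and $j\in S$, let $|S,j\rangle$ be the normalized uniform superposition of the orderings of the multiset $S+\{j\}$. The vectors $s^{-1/2}\sum_{j\in S}|S,j\rangle$ are orthonormal. Projection onto their span accepts with probability
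$$\frac{(s+1)!}{2s}\sum_S\prod_{i\in S}p(i)\Big(\sum_{j\in S}\sqrt{p(j)}\Big)^2=\frac{s+1}{2s}\,\mathbb E\Big[\mathbf 1\{x_1,\dots,x_s\text{ distinct}\}\Big(\sum_j\sqrt{p(x_j)}\Big)^2\Big],$$
where the $x_j$ are i.i.d. from $p$.

The square is at most $2c^2$, and the indicator vanishes with probability at most $c^2$. So the acceptance probability is $\tfrac12c^2\Phi(p)^2+O(c^4)+o(1)$. For small $c$, a constant number of repetitions solves the problem. ∎

## 4 Tolerant testing

The affinity alone handles small tolerances.

**Proposition 4.1.** *If $\varepsilon'\le\varepsilon^2/4$, tolerant uniformity testing takes $O(1/\varepsilon^2)$ quantum samples.*

*Proof.* We have the standard inequalities $1-a(p)\le d_{\rm TV}(p,u)\le\sqrt{1-a(p)^2}$. The projection onto $\psi_u$ therefore rejects with probability at most $\varepsilon^2/2$ in the close case, and at least $\varepsilon^2$ in the far case. ∎

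In the rest of this section $n$ is large. Both bounds use Chebyshev nodes. Given $R>0$ and an integer $N$, parametrize $[0,R]$ by $x=R\sin^2(\theta/2)$, with $\theta\in[0,\pi]$. Then
$$\omega(x)=\sin\theta\,\sin N\theta$$
is a polynomial in $x$ of degree $N+1$. Its zeros are $\xi_j=R\sin^2(\pi j/2N)$ for $0\le j\le N$. Moreover,
$$|\omega'(\xi_j)|\asymp\frac NR,\qquad x(\theta)-x(\theta')=R\sin\frac{\theta-\theta'}2\,\sin\frac{\theta+\theta'}2.\tag{3}$$

We also use the following normalization bound. If $m=nz^2$ and $|\|v\|^2/m-1|\le\delta$, then
$$\Big|\,2d_{\rm TV}(p_v,u)-\frac1m\sum_i|v_i^2-z^2|\,\Big|\le\delta.\tag{4}$$

### 4.1 Upper bound

**Theorem 4.2.** *Let $(\log n)^{-1/3}\le\varepsilon\le1$.*

1. *With $O(n/(\varepsilon^4\log^3n))$ quantum samples, one can output $q$ such that, with probability at least $2/3$, both $\min_\pi d_{\rm TV}(p\circ\pi,q)\le\varepsilon$ and $|H(p)-H(q)|\le\varepsilon$, where $H$ is the Shannon entropy.*
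2. *If $\varepsilon^2\le\varepsilon'\le\varepsilon/C$ for a large constant $C$, tolerant uniformity testing takes $O\big((n/\log^3n)(\varepsilon'/\varepsilon^2)^4\big)$ quantum samples.*

*Proof.* Let $R=K\sqrt{\log n}$, $N=\lfloor\gamma\log n\rfloor$ and $d=4N+3$, for a large constant $K$ and a small constant $\gamma$. For an integer $1\le J\lesssim(\log n)^{1/3}$ chosen later, put
$$\theta_0=\frac{\pi J}N,\qquad z=\xi_J,\qquad m=nz^2\asymp\frac{nJ^4}{\log^3n},\qquad\alpha_i=\sqrt{m\,p(i)}.$$
Note that $z=o(1)$.

*The measurement.* Take $k\sim\mathrm{Poi}(m)$ copies. Apply the measurement on $\mathrm{Sym}^k(\mathbb C^n)$ whose outcome $\zeta\in\mathbb C^n$ has operator density $\pi^{-n}e^{-\|\zeta\|^2}(\zeta\zeta^\dagger)^{\otimes k}/k!$. The outcome has probability density
$$\pi^{-n}e^{-\|\zeta\|^2-m}\sum_k\frac{|\langle\zeta,\alpha\rangle|^{2k}}{k!^2}=\mathbb E_\vartheta\,\pi^{-n}e^{-\|\zeta-e^{i\vartheta}\alpha\|^2},$$
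where $\vartheta$ is a uniform phase. Thus we observe $e^{i\vartheta}\alpha$ in standard complex Gaussian noise. Adding three suitably scaled Gaussian vectors that sum to zero gives three observations with independent noises, each of variance $3$ per coordinate.

Use the first observation $\zeta^{(1)}$ to form $S=\sum_i\zeta^{(1)}_i|\zeta^{(1)}_i|^2$. Let $A=\sum_i\alpha_i^3\ge m^{3/2}/\sqrt n\ge n^{0.9}$. Given $\vartheta$, the mean of $S$ is $e^{i\vartheta}(A+6\sum_i\alpha_i)$, and its variance is $O(n+A^{4/3})$. By Chebyshev's inequality, $\kappa=\cos(\arg S-\vartheta)$ is positive with $\kappa^2\ge1-n^{-1/2}$, with probability $1-o(1)$. Condition on this event.

Rotate the other two observations by $-\arg S$ and take real parts. We obtain independent vectors $y,y'$, each equal to $x=\kappa\alpha$ plus i.i.d. $\mathcal N(0,3/2)$ noise. Note that $p_x=p$.

*The feasible set.* Let $I=\{i:y_i'\le R/2\}$. Let $t_k(x)=T_k(2x/R-1)$, where $T_k$ is the Chebyshev polynomial, and define
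$$\hat t_k(y)=\mathbb E\,t_k(y+\mathrm{i}Z),\qquad Z\sim\mathcal N(0,3/2).$$
Call $v\ge0$ *feasible* if $(1-n^{-1/2})m\le\|v\|^2\le m$ and both of the following hold:

- For $i\in I$, we have $v_i\le R$. For every $k\le d$, we have $\big|\sum_{i\in I}(t_k(v_i)-\hat t_k(y_i))\big|\le n^{0.6}$.
- For $i\notin I$, we have $v_i\ge3R/8$ and $|v_i-y_i|\le R/8$. Moreover, $\sum_{i\notin I}(v_i-y_i)^2\le150\,(n-|I|)$.

**Claim 4.3.** *The vector $x$ is feasible with probability at least $0.9$.*

*Proof.* For large $K$, all coordinates of $y-x$ and $y'-x$ are at most $R/8$ in absolute value, with probability $1-o(1)$. This gives the coordinatewise conditions. The last sum is controlled by Markov's inequality.

Circular Gaussian noise preserves the expectation of a polynomial, so $\mathbb E\,\hat t_k(y_i)=t_k(x_i)$. The bound $|T_k(w)|\le(1+2|w|)^k$ and the Gaussian moment bounds give, for $x_i\le R$ and $k\le d$,
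$$\mathbb E\,\hat t_k(y_i)^2\le\big(3+O(\sqrt d/R)\big)^{2d}\le n^{0.1},$$
provided $\gamma$ is small. The set $I$ is independent of $y$. Chebyshev's inequality and a union bound over $k$ finish the proof. ∎

From now on, let $x$ and $v$ be any two feasible vectors. Suppose that $P$ has degree at most $d$ and is bounded on $[0,R]$ by a fixed power of $\log n$. Its Chebyshev coefficients are at most twice that bound, so
$$\Big|\sum_{i\in I}\big(P(x_i)-P(v_i)\big)\Big|\le n^{0.7}.\tag{5}$$
There are $O(m/R^2)$ indices outside $I$. On them,
$$|x_i-v_i|\le R/4,\qquad x_i\asymp v_i,\qquad\sum_{i\notin I}(x_i-v_i)^2\lesssim m/R^2.\tag{6}$$

**Claim 4.4.** *If $F$ is absolutely continuous and $|F'(r)|\le r(1+|\log(r/z)|)$, then*
$$\Big|\sum_i\big(F(x_i)-F(v_i)\big)\Big|\lesssim m\Big(\frac1J+\frac{\log\log n}{\sqrt{\log n}}\Big).$$

*Proof.* Assume $F(0)=0$, and let $G(\theta)=F(R\sin^2(\theta/2))$. Since $z\asymp R\theta_0^2$ and $t^3(1+|\log t|)\lesssim1+t^4$,
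$$|G'(\theta)|\lesssim\frac{z^2}{\theta_0}\Big(1+\frac{\theta^4}{\theta_0^4}\Big).$$

Convolve $G$ with the Jackson kernel, the probability density on $[-\pi,\pi]$ proportional to $(\sin(Ns/2)/\sin(s/2))^8$. Its $j$-th absolute moment is $O(N^{-j})$ for $j\le5$. The convolution is an even trigonometric polynomial of degree at most $d$. It is therefore a polynomial $P$ in $r=R\sin^2(\theta/2)$, and
$$|P(r)-F(r)|\lesssim\frac{z^2}{N\theta_0}\Big(1+\frac{\theta^4}{\theta_0^4}\Big)\lesssim\frac{z^2+r^2}J.$$
By (5), the indices in $I$ contribute $O(m/J)$.

For $i\notin I$ with $x_i\le R^5$, we have $|F'|\lesssim x_i\log\log n$ between $x_i$ and $v_i$. By (6) and Cauchy–Schwarz, these indices contribute $O(m\log\log n/R)$. For $x_i>R^5$, the difference is $O(Rx_i\log n)=O(x_i^2/R^2)$, so these contribute $O(m/R^2)$. ∎

For part 1, take $J$ to be a large multiple of $1/\varepsilon$, and output $p_v$ for any feasible $v$. By Kantorovich duality, the $\ell_1$ distance between the sorted vectors $(x_i^2)$ and $(v_i^2)$ is the supremum of $\sum_i(f(x_i^2)-f(v_i^2))$ over $1$-Lipschitz $f$. Apply Claim 4.4 to $F(r)=f(r^2)/2$.

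For the entropy, apply the claim to $F(r)=\frac12r^2\log(r/z)$, and use
$$H(p_v)=\log\frac{\|v\|^2}{z^2}-\frac4{\|v\|^2}\sum_iF(v_i).$$
In both cases, replacing $\|x\|^2$ and $\|v\|^2$ by $m$ changes the result by $O(n^{-1/2}\log n)$. This proves part 1.

Part 2 needs an approximation that is accurate in a relative sense near $z$.

**Claim 4.5.** *If $\varepsilon'\ge1/\log n$ and $d_{\rm TV}(p_x,u)\le\varepsilon'$, then $d_{\rm TV}(p_v,u)\lesssim\varepsilon'+\sqrt{\varepsilon'/J}$.*

*Proof.* Let
$$L(r)=\frac{\omega(r)}{\omega'(z)(r-z)},\qquad h=\frac zJ\asymp\frac{R\theta_0}N.$$
The polynomial $L$ has degree $N$, and $L(z)=1$. By (3) and the inequality $\sin\theta\le2\sin\frac{\theta+\theta_0}2$,
$$|L(r)|\lesssim\min\Big(1,\frac1{N|\theta-\theta_0|}\Big).$$
Changing variables gives $\int_0^RL^4\lesssim h$. By Bernstein's inequality in $\theta$, we have $L\ge1/2$ whenever $|r-z|\le ch$, for some constant $c>0$.

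Define $Q$ by $Q''=L^4/h$ and $Q(z)=Q'(z)=0$. The preceding bounds give
$$Q(r)\asymp\min\big(|r-z|,\;(r-z)^2/h\big)\qquad\text{on }[0,R].$$
The polynomial $P(r)=(r+z)Q(r)$ has degree at most $d$ and satisfies
$$0\le P(r)\lesssim|r^2-z^2|\lesssim P(r)+\sqrt{h(r+z)P(r)}.$$

By (4) and (5), $\sum_{i\in I}P(v_i)\lesssim\varepsilon'm$. Also $h\sum_i(v_i+z)\le2m/J$. Cauchy–Schwarz gives
$$\sum_{i\in I}|v_i^2-z^2|\lesssim m\big(\varepsilon'+\sqrt{\varepsilon'/J}\big).$$
Outside $I$, (6) gives $|v_i^2-z^2|\lesssim|x_i^2-z^2|$. Apply (4) again. ∎

For part 2, take $J$ to be a large multiple of $\varepsilon'/\varepsilon^2$. Accept exactly when some feasible vector defines a distribution $\varepsilon'$-close to $u$. Suppose that the true vector is feasible. Then the test accepts in the close case. Whenever it accepts, Claim 4.5, with the true vector in the role of $v$, gives $d_{\rm TV}(p,u)\le\varepsilon$. ∎

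### 4.2 Lower bound

**Theorem 4.6.** *There is a constant $C$ such that the following hold.*

1. *If $\varepsilon\ge(\log n)^{-1/3}$ and $C\varepsilon^2\le\varepsilon'\le\varepsilon/C$, tolerant uniformity testing requires $\Omega\big((n/\log^3n)(\varepsilon'/\varepsilon^2)^4\big)$ quantum samples.*
2. *Estimating the entropy within $1/C$ requires $\Omega(n/\log^3n)$ quantum samples.*

Taking $\varepsilon'=\varepsilon/C$ in part 1 gives the lower bound $\Omega(n/(\varepsilon^4\log^3n))$ for estimating $d_{\rm TV}(p,u)$ within $\varepsilon/4$. It therefore gives the same bound for learning $p$ up to relabeling.

*Proof.* Now take $N=\lceil2\log n\rceil$ and $R=e^{-3}\sqrt N$. We draw the amplitudes independently from one of two measures with matching moments.

**Claim 4.7.** *If probability measures $\mu,\nu$ on $[0,R]$ have equal moments up to degree $N$, then*
$$\big\|\mathbb E_{v\sim\mu^n}\Gamma(v)-\mathbb E_{v\sim\nu^n}\Gamma(v)\big\|_1\le2/n.$$

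*Proof.* The single-mode state extends to the entire function
$$\Gamma(w)=e^{-w^2}\sum_{j,k}\frac{w^{j+k}}{\sqrt{j!\,k!}}\,e_je_k^\dagger,$$
whose trace norm is at most $e^{2|w|^2}$. Cauchy's estimate on the circle $|w|=\sqrt N$ bounds its $r$-th Taylor coefficient by $e^{2N}N^{-r/2}$.

On $[0,R]$, the terms beyond degree $N$ therefore have total norm at most $e^{2N}\sum_{r>N}e^{-3r}\le n^{-2}$. The lower-degree terms have the same expectation under $\mu$ and $\nu$. Sum the resulting bound over the $n$ modes. ∎

**Claim 4.8.** *There is $t_0>0$ with the following property. For every $0<t\le t_0$ and every integer $1\le J\le N/4$, there are $\mu,\nu$ as in Claim 4.7, with common second moment $s^2\asymp R^2J^4/N^4$, such that*
$$\mathbb E_\mu\Big|\frac{X^2}{s^2}-1\Big|\lesssim\frac{t^2}J,\qquad\mathbb E_\nu\Big|\frac{X^2}{s^2}-1\Big|\gtrsim\frac tJ.$$
*If $J=1$, then also $|\mathbb E_\mu X^2\log X-\mathbb E_\nu X^2\log X|\gtrsim t^2s^2$.*

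*Proof.* The statement is invariant under scaling, so work with $R=N^2$. Let $z$ correspond to the angle $\pi(J+\frac12)/N$, and put $h=tJ$. By (3),
$$z\asymp J^2,\qquad|\xi_j-z|\asymp|j-J-\tfrac12|\,(j+J),\qquad|\omega(z)/\omega'(\xi_j)|\asymp J.$$
Let
$$W(x)=\omega(x)(x-z)\big((x-z)^2-h^2\big).$$
For small $t_0$, its $N+4$ roots are distinct and lie in $[0,R]$. Give each root $x$ the weight $\eta(x)=h^2\omega(z)/W'(x)$. The signed measure $\eta$ is a multiple of a divided difference, so it annihilates all polynomials of degree at most $N+2$.

Moving from $z$ to $z\pm h$ changes the angle by $O(t/N)$. Hence
$$\eta(z)=-1,\qquad\eta(z\pm h)=\tfrac12+O(t),\qquad|\eta(\xi_j)|\lesssim\frac{t^2J^3}{|\xi_j-z|^3}.$$
It follows that $\sum_j|\eta(\xi_j)|\lesssim t^2$. Since $\xi_j+z\lesssim(j+J)^2$, we also have
$$\sum_j|\eta(\xi_j)|\,|\xi_j^2-z^2|\lesssim t^2J^3\sum_j\frac1{(j-J-\frac12)^2}\lesssim\frac{z^2t^2}J.$$

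Let $\mu$ and $\nu$ be the normalized negative and positive parts of $\eta$. Both parts have mass $1+O(t^2)$. The measure $\mu$ is supported on $z$ and the $\xi_j$. The last display therefore gives $s^2=z^2(1+O(t^2/J))$, together with the bound for $\mu$. The measure $\nu$ puts mass $1-O(t)$ on $z\pm h$, where $|x^2-z^2|\asymp z^2t/J$. This gives the bound for $\nu$.

For the last assertion, use
$$-x^2\log x=\int_0^\infty\Big(\frac{r^2}{x+r}-r+x-\frac{x^2}{1+r}\Big)\,dr.$$
The measure $\eta$ annihilates the last three terms. By partial fractions, $\sum_x1/(W'(x)(x+r))=-1/W(-r)$, and this has constant sign for $r>0$. Thus
$$\Big|\sum_x\eta(x)\,x^2\log x\Big|=h^2|\omega(z)|\int_0^\infty\frac{r^2\,dr}{|W(-r)|}.$$

For $r\in[1,2]$, write $r=N^2\sinh^2(\varphi/2)$, so that $\varphi\asymp1/N$. Then $|\omega(-r)|=\sinh\varphi\,\sinh N\varphi\lesssim1/N$. When $J=1$, we also have $|\omega(z)|\asymp1/N$ and $z,s\asymp1$. The right-hand side is therefore $\Omega(t^2)$. ∎

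Return to $R=e^{-3}\sqrt N$, and put $m=ns^2\asymp nJ^4/\log^3n$. Draw $v$ from $\mu^n$ or $\nu^n$.

The coordinates are at most $R$. By Chebyshev's inequality, with probability $1-o(1)$, each of the three averages
$$\frac1m\sum_iv_i^2,\qquad\frac1m\sum_i|v_i^2-s^2|,\qquad\frac1m\sum_iv_i^2\log v_i$$
is within $n^{-1/3}$ of its expectation. Measuring the number of copies in $\Gamma(v)$ then yields at least $m/2$ quantum samples from $p_v$, with probability $1-o(1)$. By Claim 4.7, no algorithm using $m/2$ quantum samples distinguishes the two cases with constant advantage.

For part 1, take $t=C_1\varepsilon J$ and $J=\lfloor c_1\varepsilon'/\varepsilon^2\rfloor$. Choose the constant $C_1$ large, and then $c_1$ small. If $C$ is large enough, the hypotheses give $1\le J\le N/4$ and $t\le t_0$. By Claim 4.8 and (4), with probability $1-o(1)$ the distribution $p_v$ is $\varepsilon'$-close to uniform under $\mu$, and $\varepsilon$-far from uniform under $\nu$.

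For part 2, take $J=1$ and $t=t_0$. The entropy
$$H(p_v)=\log\|v\|^2-\frac2{\|v\|^2}\sum_iv_i^2\log v_i$$
concentrates around two values that differ by $\Omega(t_0^2)$. ∎
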